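\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title[Weak wave maps in high dimensions]{Global weak wave maps into simply connected targets in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global weak wave maps of bounded energy into an arbitrary closed
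simply connected Riemannian manifold. The initial data may be any smooth data
that are constant outside a compact set, and the space dimension must be large
compared with the dimension of the target. No assumption is made on the metric.
The result follows from a gluing theorem in which the Noether charges are the
only obstruction. The proof is a convex integration whose building blocks are
almost closed geodesics, wound by vortex rings that move at the speed of light.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the existence of global weak wave maps. Let $N$ be a closed
connected Riemannian manifold, isometrically embedded in a Euclidean space with
second fundamental form $A$. A wave map is a map $u:\R^{1+n}\to N$ whose tension
vanishes:
\begin{equation}\label{wm}
 \tau(u):=\Box u-A(u)(\partial^\alpha u,\partial_\alpha u)=0,
 \qquad \Box=-\partial_t^2+\Delta .
\end{equation}
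We call $u$ a \emph{weak wave map} if its space-time gradient $\partial u$ lies in
$L^\infty(\R;L^2(\R^n))$ and \eqref{wm} holds in distributions.

Global weak solutions with large data are known in two situations. Shatah
\cite{Sh} constructed them for spheres, and Freire \cite{F} for compact
homogeneous spaces; see also \cite{Zh}. M\"uller and Struwe \cite{MS} treated
all targets for $n=2$. For general targets and $n\ge3$ existence is a
long-standing open problem, see \cite{GW} and, for background, \cite{SS}. On the
sphere $S^2$, equation \eqref{wm} is equivalent to the conservation of angular
momentum, $\partial^\alpha(u\times\partial_\alpha u)=0$, which survives weak
limits. Already on an ellipsoid of revolution the conservation laws no longer
determine the equation. Our main result covers all such targets in high dimensions.

\begin{theorem}\label{main}
For every $k$ there is an $n_0(k)$ with the following property. Let
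$n\ge n_0(k)$, and let $N$ be a closed manifold of dimension at most $k$ whose
universal cover is the Riemannian product of a compact manifold and a Euclidean
space. Then for all smooth data $(u,\partial_tu)|_{t=0}$ that equal $(p,0)$,
$p\in N$, outside a compact set, there is a global weak wave map with these data
and with $\partial u\in C_b(\R;L^2)$. If $N$ is not flat, there are infinitely many.
\end{theorem}

The hypothesis holds for every metric on a closed manifold with finite
fundamental group and, by \cite{CG}, for every closed manifold of nonnegative
Ricci curvature. The theorem does not solve the whole problem. The number $n_0$
is large and we have not computed it, general data of finite energy are not
covered, and no energy inequality is claimed.

We correct an approximate solution by convex integration \cite{DS}, and we regard
its tension as a field of forces on $N$. A system of forces with no net Noether
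charge can be balanced by geodesic bars. The key observation is that a bar can
be realized, with small error, between two points of a light ray. Indeed, by
Poincar\'e recurrence its geodesic nearly closes up, so that \eqref{wm} nearly
reduces to the linear wave equation for an angle. Since $N$ is simply connected,
this angle may have vortices. A vortex moving at the speed of light produces
almost no tension, and a solenoid made of such vortices carries the required flux.

Several ingredients are borrowed. Gluing modulo conserved quantities is known
for the Einstein constraints \cite{CS} and the Euler equations \cite{IO}.
Disjoint building blocks were introduced in \cite{DaS} and concentrated ones in
\cite{BV}, and extra space dimensions were used for concentration in \cite{L}.
That thin sets act on a solution through their capacity goes back to \cite{CM}.
Convex integration was applied to a semilinear wave equation in \cite{QZ}.
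Non-uniqueness of weak wave maps for special singular data was shown in
\cite{CST,W}. For harmonic maps into $S^2$, very irregular weak solutions and
nonconstant ones with constant trace were found variationally in \cite{R,Zi}.

In Section 2 we describe one step of the iteration and collect some facts about
the target. In Section 3 we show that the iteration converges, which gives the
gluing theorem and Theorem \ref{main}. The building block is constructed in
Section 4. Sections 5 and 6 carry out the two halves of the step.

\section{The charge transport method}
Except in Section 3.2, $N$ is closed and simply connected, of dimension $k\ge2$.
Let $\Pi$ be the nearest point projection onto $N$, and let $\g$ be the space of
Killing fields of $N$, which may be trivial. The \emph{charge} of $v\in T_yN$ is
the element $\mu(y,v):\mathcal K\mapsto\langle\mathcal K(y),v\rangle$ of $\g^*$.
It is constant along geodesics, and every $C^2$ map satisfies Noether's identity
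\begin{equation}\label{noether}
 \Div J(u)=\kappa(u),\qquad J^\alpha(u):=\mu(u,\partial^\alpha u),\quad
 \kappa(u):=\mu(u,\tau(u)).
\end{equation}
We write $X=(t,x)$, $m=n-1$, and
$\|f\|=\sup_t\int_{\R^n}|f(t,x)|\,dx$.

\begin{definition}
A \emph{state of size $(\lambda,\E)$} consists of a $C^3$ map $u:\R^{1+n}\to N$,
a $\g^*$-valued measurable vector field $R$ (the stress), and a $1$-Lipschitz
function $\rho:\R^{1+n}\to[\lambda^{-1},1]$, such that $\Div R=\kappa(u)$ and
\[
 |\partial^ju|\le\rho^{-j}\ \ (j=1,2,3),\qquad |R|\le\rho^{-1},\qquad
 \bigl\||\tau(u)|+\rho|\partial\tau(u)|+|R|/\rho\bigr\|\le\E .
\]
Its \emph{error set} is $\mathcal Z=\supp\tau(u)\cup\supp R$.
\end{definition}

One step of the method is the following statement, proved in Sections 4--6.

\begin{proposition}\label{step}
There is a $\beta=\beta(k)\ge1$ such that the following holds for $n$ large in
terms of $k$ and $\lambda$ large in terms of $n$ and $N$. Put
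$\Lambda=\lambda^{1/n}$. Given a state $(u,R,\rho)$ of size $(\lambda,\E)$ with
$\E\ge\lambda^{-1}$ and $\mathcal Z\subset\{|x|\le1\}$, there is a state
$(u',R',\rho')$ of size $(\Lambda^\beta\lambda,\Lambda^{-1}\E)$ with
$\rho'\le\rho/2$ and
\[
 \bigl\||\partial(u'-u)|^2\bigr\|\le\Lambda^\beta\E .
\]
Moreover, $u'=u$ and $R'=0$ at distance more than $\sup\rho$ from $\mathcal Z$.
\end{proposition}

It is essential that $\beta$ does not depend on $n$. Accordingly, constants in
$\lesssim$ may depend on $n$ and $N$, but \emph{the constants in exponents $O(1)$
and $O(n)$ depend only on $k$}. In each of Sections 4--6 a small scale $\eps$ is
chosen last. There, $f\preceq g$ means $f\le\Lambda^{O(1)}g$ (in Section 4,
$f\le K^{O(1)}g$) with an exponent independent of the choice of $\eps$.

A light ray with direction $(1,\mathbf n)$ has \emph{ray coordinates}
$(t,\theta,z)$. After a translation, $\theta=x\cdot\mathbf n-t$ and $z\in\R^m$ is
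the part of $x$ orthogonal to $\mathbf n$. In these coordinates
\begin{equation}\label{ray}
 \Box=2\partial_t\partial_\theta+\Delta_z-\partial_t^2,\qquad
 J^0(u)=\mu(u,\partial_\theta u-\partial_tu).
\end{equation}

We shall need four facts about the target. Geodesics have unit speed.

\begin{lemma}\label{fill}
Let $y_0,y_1$ be curves in $N$, defined on $\R$ or on a circle of length at least
$1$, with $C^3$ norms $\lesssim1$. They are joined by a homotopy $Y(t,c)$,
$0\le c\le1$, with $C^3$ norm $\lesssim1$. If $y_0=y_1$ outside an interval, then
$Y$ may be taken independent of $c$ at distance at least $1$ from that interval.
\end{lemma}
\begin{proof}
Cut the domain into intervals of length about $1/4$, and join $y_0$ to $y_1$ by
minimizing geodesics at the division points. This defines $Y$ on the boundaries
of a row of rectangles. These boundary loops are uniformly Lipschitz, so they
form a precompact family of contractible loops, and they have uniformly Lipschitz
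fillings. Use the trivial filling where the curves agree. Then mollify at a small
fixed scale, restore the prescribed values with cutoffs, and apply $\Pi$.
\end{proof}

\begin{lemma}\label{loop}
For every geodesic $\gamma$ and small $\eta>0$ there is a smooth
$\Gamma:\R/D\Z\to N$, with $C^3$ norm $\lesssim1$ and
$1\le D\lesssim\eta^{1-2k}$, such that $\Gamma=\gamma$ on $[-\diam N,\diam N]$ and
$\int_0^D|\nabla_{\dot\Gamma}\dot\Gamma|\lesssim\eta$.
\end{lemma}
\begin{proof}
Let $d_0=\diam N$. The $\eta$-ball about $\dot\gamma(0)$ in the unit tangent
bundle has Liouville measure $\gtrsim\eta^{2k-1}$. So some geodesic $\gamma'$
starts in this ball and returns to it at a time $D=j(2d_0+3)$ with
$1\le j\lesssim\eta^{1-2k}$. Interpolate from $\gamma$ to $\gamma'$ on
$[d_0,d_0+1]$, and from $\gamma'$ to $\gamma(\cdot-D)$ on $[D-d_0-1,D-d_0]$.
In both places the two geodesics are $O(\eta)$-close in $C^3$.
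\end{proof}

A force system is an element of the algebraic direct sum $\bigoplus_{y\in N}T_yN$.
A \emph{bar system} consists of $\dot\gamma(0)$ at $\gamma(0)$ and
$-\dot\gamma(l)$ at $\gamma(l)$, where $\gamma$ is a geodesic and
$|l|\le\diam N$. It has total charge zero, and its negative is again a bar system.
The next lemma is a form of the classical duality between static and
infinitesimal rigidity.

\begin{lemma}\label{statics}
There are finite sets $\mathcal P_0\subset\mathcal P\subset N$ such that:
\begin{enumerate}
\item[(i)] every $v\in T_yN$ equals $\sum_{a=1}^kc_a\dot\gamma_a(0)$, where
$\sum|c_a|\lesssim|v|$ and the $\gamma_a$ are minimizing geodesics from $y$ to
$\mathcal P_0$, chosen measurably in $y$;
\item[(ii)] every element of $\g^*$ is the total charge of a system on $\mathcal P_0$;
\item[(iii)] the systems on $\mathcal P_0$ of total charge zero lie in the span of
finitely many bar systems with ends in $\mathcal P$.
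\end{enumerate}
\end{lemma}
\begin{proof}
A sufficiently fine net $\mathcal P_0$ satisfies (i). By (i), a Killing field
vanishing on $\mathcal P_0$ vanishes identically, which gives (ii). A linear
functional on all force systems is a vector field $\mathcal K$, a priori without
any regularity. If it annihilates the bar systems, then
$\langle\mathcal K(y),\exp_y^{-1}p\rangle=-\langle\mathcal K(p),\exp_p^{-1}y\rangle$
for nearby $y,p$. Using $k$ fixed points $p$, we see that $\mathcal K$ is smooth.
As $\langle\mathcal K,\dot\gamma\rangle$ is constant along geodesics, it is a
Killing field. Hence the bar systems span all systems of total charge zero. Apply
this to a basis of those supported on $\mathcal P_0$.
\end{proof}

Fix $p_0\in N$. A \emph{profile} is a smooth map $W:\R\times\R^m\to N$ which equals
$p_0$ outside a compact subset of $\{|z|<1\}$ and is homotopic to $p_0$ through
such maps. Its charge is $\mathcal Q(W)=\iint\mu(W,\partial_\vt W)\,d\vt\,dz$.

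\begin{lemma}\label{stack}
For each $\mathsf q\in\g^*$ there are profiles $W_a$, $a\in\R$, with all
derivatives in $(a,\vt,z)$ bounded, such that $\mathcal Q(W_a)=a\mathsf q$,
$W_a=p_0$ unless $-1\le\vt\le|a|+1$, and $\partial_aW_a=0$ unless
$\vt\in[-1,0]\cup[|a|-1,|a|+1]$. Moreover, $W_0$ can be contracted through
profiles of charge zero supported in $-1\le\vt\le0$.
\end{lemma}
\begin{proof}
If a Killing field has zero integral along every loop, it is the gradient of a
function with zero Hessian, so it vanishes. Thus the charges of loops span $\g^*$.
So do those of profiles, as one sees by contracting a loop in a thin layer near
$|z|=1$. Therefore the derivatives of $\mathcal Q$ along paths of profiles span $\g^*$.

Now $\mathcal Q$ is additive under juxtaposition in $\vt$, invariant under
dilation of $\vt$, and odd under reflection. Juxtapose $\dim\g$ paths with
independent derivatives, apply the inverse function theorem, and append the mirror
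image of the base profile. Taking several copies, we obtain a smooth family $V_c$,
for $c$ in any prescribed ball of $\g^*$, with $\mathcal Q(V_c)=c$. The profile
$V_0$ consists of mirror pairs, so it contracts with charge zero.

Place $\lfloor|a|\rfloor$ copies of $V_{\pm\mathsf q}$, where $\pm$ is the sign of
$a$, in consecutive unit intervals starting at $\vt=0$. In the next interval place
the stage $|a|-\lfloor|a|\rfloor$ of a homotopy from $p_0$ to $V_{\pm\mathsf q}$
that is stationary near its ends. The missing charge $c(a)$ is bounded with all
derivatives. Place $V_{c(a)}$ in $-1\le\vt\le0$.
\end{proof}

\section{The iteration converges}
The main result of this section is the following gluing theorem.

\begin{theorem}\label{glue}
Let $N$ be closed and simply connected, and let $n\ge n_0(k)$. Let
$v:\R^{1+n}\to N$ be bounded in $C^3$, and let $R$ be a bounded field with
$\Div R=\kappa(v)$. Assume that $v$ is constant and $R=0$ for large $|x|$. Then,
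for every $\delta>0$, there is a weak wave map $u$ with
$\partial u\in C_b(\R;L^2)$ which equals $v$ at distance more than $\delta$ from
$\supp\tau(v)\cup\supp R$.
\end{theorem}

\begin{corollary}\label{cor}
For such $N$ and $n$ the following hold.
\begin{enumerate}
\item[(i)] Let $v$ be bounded in $C^3$ and constant for large $|x|$, with $\tau(v)$
compactly supported. Then $v$ agrees with a weak wave map outside a compact set if
and only if $\int\kappa(v)=0$.
\item[(ii)] There are nonconstant weak wave maps that are constant outside a
compact subset of space-time.
\end{enumerate}
\end{corollary}
\begin{proof}
If $\int\kappa(v)=0$, then $\Div R=\kappa(v)$ has a bounded solution with compact
support. The condition is necessary because weak wave maps satisfy $\Div J=0$.
For (ii), let $v$ equal $p$ outside a ball and $p'\ne p$ near its center, and take
$R=J(v)$ and $\delta$ small.
\end{proof}

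\subsection{Proof of Theorem \ref{glue}}
Take $n_0>\beta^2$ large enough for Proposition \ref{step}. After scaling, $v$ is
constant and $R=0$ for $|x|\ge1/2$. For a small constant
$\rho_0<\min(\delta,1)/4$, the triple $(v,R,\rho_0)$ is a state of size
$(\lambda_0,\E_0)$ for some $\E_0\ge1$ and all large $\lambda_0$. Proposition
\ref{step} gives states $(u_q,R_q,\rho_q)$ of sizes
\[
 \lambda_{q+1}=\lambda_q^{1+\beta/n},\qquad
 \E_q=\E_0(\lambda_0/\lambda_q)^{1/\beta}\ge\lambda_q^{-1}.
\]
All changes occur within distance $2\rho_0$ of the first error set, and
\[
 \bigl\||\partial(u_{q+1}-u_q)|^2\bigr\|
 \le\E_0\lambda_0^{1/\beta}\lambda_q^{\beta/n-1/\beta}.
\]
The exponent of $\lambda_q$ is negative. Hence $u_q-v$ and $\partial u_q$ converge
in $C_b(\R;L^2)$. Since $\|\tau(u_q)\|\to0$, the limit solves \eqref{wm}. \qed

\subsection{Proof of Theorem \ref{main}}
We may take $n_0$ nondecreasing in $k$. First let $N$ be simply connected. The data
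have a smooth solution $\tilde u$ for $|t|\le3T$, for some $T>0$, and it is constant
for large $|x|$ \cite{SS}. Put $v(t)=\tilde u(g(t))$, where $|g|\le3T$, $g(t)=t$ for
$|t|\le2T$, and $g'=0$ for large $|t|$. Let $\chi(t)$ vanish for $|t|\le T$ and
equal $1$ for $|t|\ge2T$. The bounded field
\[
 R=\chi J(v)-\Bigl(\int_0^t\chi'J^0(v)\,dt'\Bigr)\partial_t
\]
vanishes for $|t|\le T$, and $\Div R=\chi\kappa(v)=\kappa(v)$. Theorem \ref{glue}
gives a weak wave map equal to $\tilde u$ near $t=0$ and to $p$ for large $|x|$.
Inserting translates of the map in Corollary \ref{cor}(ii) into the latter region,
at positive times, gives infinitely many solutions.

In general, lift the data to the universal cover $N_0\times\R^j$. Treat the $N_0$
component as above, and solve the linear wave equation for the other component.
The covering map is a local isometry. So the projected approximations still have
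tension tending to zero and converge strongly in $H^1_{\rm loc}$, and their limit
is the required solution. If $N$ is not flat, $N_0$ is not a point. Taking $p'$
close to $p$ above, we obtain infinitely many distinct projections. \qed

\section{A force may be carried along a light ray}
In this section we use ray coordinates, also to measure distances. Let $K$ be
large, $1\le T\lesssim1$, and $\eps\le K^{-C}$ for a large $C=C(k)$. Put
\[
 r=\eps^{1.01},\qquad \Sigma=\{0\le t\le T,\ 0\le\theta\le\eps,\ z=0\}.
\]
Let $V=(1+\dist(\cdot,\Sigma)/r)^{2-m}$ within distance $2\eps$ of the
\emph{ribbon} $\Sigma$, and $V=0$ elsewhere. Then $\|V\|\lesssim\eps^3r^{m-2}$.
Let $\psi_\eps$ be a smooth radial mollifier on $\R^m$, supported in
$\eps/2\le|z|\le\eps$.

\begin{theorem}\label{block}
Let $n$ be large, $\gamma$ a geodesic, and $|l|\le\diam N$. There is a
$G\in[1,K^{O(1)}]$, independent of $\eps$, with the following property. Put
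$w=G\eps r^{m-2}$. Let $y(t)$ be any curve in $N$ with $|y^{(j)}|\lesssim K^j$ for
$j\le3$, equal to $\gamma(0)$ for $t\le2/K$ and to $\gamma(l)$ for $t\ge T-2/K$.
Then there is a $C^3$ map $U=y+\xi$ into $N$ such that:
\begin{enumerate}
\item[(a)] $\xi$ is supported in $\{0\le t\le T,\ 0\le\theta\le\eps,\ |z|\le\eps\}$,
and in $|z|\le4r$ when $1/K\le t\le T-1/K$. For $j\le3$ we have
$|\partial^j\xi|\preceq r^{-2j}V$, and $|\partial^j\xi|\preceq r^{-j}V$ where $|z|\ge4r$.
\item[(b)] $\tau(U)=\tau(y)+f+E$, where $\|E\|\lesssim w/K$ and
\[
 f=w\bigl(\varphi_0\,\dot\gamma(0)-\varphi_1\,\dot\gamma(l)\bigr),\qquad
 \varphi_j=\phi_j(t)\,\eps^{-1}1_{[0,\eps]}(\theta)\,\psi_\eps(z).
\]
Here $\phi_0,\phi_1$ are probability densities on $[0,1/K]$ and $[T-1/K,T]$, with
$|\phi_j|\lesssim K$ and $|\phi_j'|\lesssim K^2$.
\item[(c)] With $r_2=5r(GK)^{1/(m-2)}$, we have
$\|1_{|z|\ge r_2}|\partial\xi|^2\|\lesssim Kw$.
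\end{enumerate}
\end{theorem}

\subsection{The solenoid}
We first build a model that is periodic in $\theta$. Replace $(\theta,z)$ by
$(r^2\theta,rz)$, so that $\Box=r^{-2}\Box_0-\partial_t^2$ with
$\Box_0=2\partial_t\partial_\theta+\Delta_z$. Let $\tau_0$ and
$Q(F,F)=2F_tF_\theta+|\nabla_zF|^2$ be the corresponding tension and null form.
Three parameters $M,\eta^{-1},d^{-1}\le K^{O(1)}$ will be chosen in this order.

The radius of the solenoid is $a(t)=a_0(K\min(t,T-t))$. Here $a_0(s)=(s-\frac14)_+$
for $s\le\frac12$, $a_0=1$ for $s\ge\frac34$, and $a_0$ is nondecreasing and smooth
for $s>\frac14$. Where $a>0$, put
\[
 \nu=\frac{|z|}a-1,\qquad
 \vt=\theta+\frac{a'}{2a}|z|^2-\frac12\int_{T/2}^taa''.
\]
Then $Q(\vt,\nu)=0$, $Q(\vt,t)=1$, $Q(\vt,\vt)=aa''\nu(\nu+2)$ and
$\Box_0\vt=ma'/a$. So a function $F(t,\vt,\nu)$ satisfies
\begin{align}
 \Box_0F&=2F_{t\vt}+aa''\nu(\nu+2)F_{\vt\vt}+\frac{ma'}aF_\vt+\Delta'F,\label{box}\\
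 Q(F,F)&=2F_tF_\vt+aa''\nu(\nu+2)F_\vt^2+|\nabla'F|^2,\label{null}
\end{align}
where $\nabla'$ and $\Delta'$ act in $z$ at fixed $(t,\vt)$. The coefficient of
$F_{\vt\vt}$ vanishes at $\nu=0$. This says that the rings $\{\nu=0,\ \vt=\text{const}\}$
move at the speed of light.

We place vortices on these rings. Put $h=M^{-2/3}$, $s=M\vt$ and $v=\nu/h$. Let
$\omega(v)$ be smooth, odd and nondecreasing, equal to $v(v^2+d^2)^{1/4}$ for
$|v|\le\frac14$ and to $1$ for $v\ge1$, with derivatives bounded uniformly in $d$
for $|v|\ge\frac14$. Define
\[
 Z=1+\omega(v)+(1-\omega(v))e^{2\pi is},\qquad \Psi=\frac{\arg Z}{2\pi}\in\R/\Z,
\]
and $\Psi=0$ where $a=0$. Thus $\Psi=s$ for $\nu\le-h$ and $\Psi=0$ for $\nu\ge h$.
Let $\chi_1$ be a cutoff in $|Z|$, equal to $1$ for $|Z|\le d^{3/2}$ and to $0$ for
$|Z|\ge2d^{3/2}$. Since $|Z|^2=4\cos^2\pi s+4\omega^2\sin^2\pi s$, we have
\[
 |Z|\gtrsim|s-\tfrac12|+(|v|+d)^{3/2}
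 \quad\text{on }\{0\le s\le1,\ |v|\le1,\ |Z|\ge d^{3/2}\}.
\]
Also $|\omega^{(j)}|\lesssim(|v|+d)^{3/2-j}$. Hence on this set both $\zeta=\Psi$
and $\zeta=\chi_1$ satisfy
\begin{equation}\label{maj}
\begin{split}
 1+|\zeta_s|+|v|(|\zeta_{ss}|+\zeta_s^2)+|\zeta_{vv}|+\zeta_v^2
 &\lesssim(|v|+d)^{-1/2}|Z|^{-1}\\
 &\lesssim\mathcal W:=|v|^{-3/4}|s-\tfrac12|^{-5/6}.
\end{split}
\end{equation}
The function $\mathcal W$ is integrable and independent of $d$.

Next we add the field that leaves the solenoid. Let $c_m$ be the volume of the unit
ball of $\R^m$. Let $g$ be a radial cutoff, equal to $1$ for $|z|\le1-h$ and to $0$
for $|z|\ge1+h$, with $\int g=c_m$. Let $\Phi(t,z)$ be the decaying solution of
\[
 \Delta_z\Phi=-\frac{ma'}a\,g(z/a)+c_m(a^m)'\psi_{\eps/r}(z).
\]
The right side is radial with integral zero. So $\Phi=0$ for $|z|\ge\eps/r$, and
for $|z|\ge2a$ we have $\Phi=(a^m)'\mathcal G(z)$ with
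$|\partial^j\mathcal G|\lesssim|z|^{2-m-j}$.

Take $\Gamma$ and $D$ from Lemma \ref{loop}. Let $\sigma(t)$ pass smoothly from $0$
to $l$ on $[T/3,2T/3]$. Lemma \ref{fill} gives a homotopy $H$ from
$H(\cdot,0)=\Gamma$ to a constant $H(\cdot,1)$. Applied in the variable $Kt$, it also
gives a homotopy $Y$ from $Y(\cdot,0)=y$ to $Y(\cdot,1)=\gamma(\sigma)$, which is
trivial outside $[1/K,T-1/K]$. Let $\chi_0(z)$ equal $1$ for $|z|\le3$ and $0$ for
$|z|\ge4$. At each endpoint $t_*$ of $\supp a$, let $\chi_2$ equal $1$ on
$\{|t-t_*|\le K^{-2},\ |z|\le4/K\}$ and vanish outside the doubled box. Define
\begin{gather*}
 F=\sigma+D(M\Phi+\Psi)\in\R/D\Z,\qquad 1-\chi=(1-\chi_1)(1-\chi_2),\qquad G=c_mDM,\\
 U_0=Y(t,\chi_0)+H(F,\chi)-\gamma(\sigma).
\end{gather*}
At each point one of the first two terms equals $\gamma(\sigma)$, so $U_0$ takes
values in $N$. The singularities of $F$ lie in the interior of $\{\chi=1\}$. Hence
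$U_0$ has $C^3$ norm $\preceq1$.

\subsection{The solenoid has small tension}
Write $|f|_*$ for the supremum in $t$ of the $z$-integral of the $\theta$-mean of $|f|$.

\begin{lemma}\label{model}
The parameters can be chosen so that
\[
 \bigl|\tau_0(U_0)-G(a^m)'\psi_{\eps/r}\,\dot\gamma(\sigma)\bigr|_*\lesssim G/K.
\]
\end{lemma}
\begin{proof}
The two doubled boxes have $z$-volume $\lesssim K^{-m}$. They contribute
$K^{O(1)-m}\le1$, because $n$ is large, and we remove them from all integrals
below. On what remains of the solenoid, $a\ge1/K$. The region where $Y$ depends on
$z$ contributes $K^{O(1)}$, independently of $M$. Where $U_0=\Gamma(F)$,
\[
 \tau_0(U_0)=\Box_0F\;\dot\Gamma(F)+Q(F,F)\,(\nabla_{\dot\Gamma}\dot\Gamma)(F).
\]

\emph{The first term.} By \eqref{box}, $\Box_0F=G(a^m)'\psi_{\eps/r}$ outside the
layer $|\nu|\le h$. On the support of this function,
$|\dot\Gamma(F)-\dot\gamma(\sigma)|\preceq(r/\eps)^{m-2}$, which is negligible. In
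the layer, \eqref{box} and \eqref{maj} give
$|\Box_0F|\le DK^{O(1)}(M^2h+M+h^{-2})\mathcal W$, with an exponent independent of
$M$. The layer has width $\lesssim h$, so it contributes $DK^{O(1)}M^{2/3}$. We fix
$M$ so that this and the contribution of $Y$ are at most $G/K$.

\emph{The second term.} Put $\alpha=|\nabla_{\dot\Gamma}\dot\Gamma|$. The first two
terms of \eqref{null} vanish for $\nu\ge h$. For $\nu<h$ they are bounded by
$DK^{O(1)}(1+|v|^{-1/2})|F_s|$. For fixed $v$, $Z$ runs once around a circle or is
constant. So $F$, as a function of $s\in\R/\Z$, is constant or takes each value at
most twice, and
\[
 \int_0^1|F_s|\,\alpha(F)\,ds\le2\int_0^D\alpha\lesssim\eta .
\]
These two terms therefore contribute $\eta DK^{O(1)}$.

For the last term of \eqref{null}, fix $(t,s)$. The region under consideration in
$\R^m$ has at most two components, each a ball, the exterior of a ball, or all of
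$\R^m$. On each, $F$ is radial, is constant for large $|z|$, and has a real lift of
oscillation at most $DK^{O(1)}$. Take a primitive $\mathcal A$ of $\alpha$ such that
$\mathcal A(F)$ vanishes on the boundary of the component, or at infinity if there is
no boundary. Then $|\mathcal A(F)|\le\eta K^{O(1)}$, and
\[
 \int|\nabla'F|^2\alpha(F)\,dz=-\int\mathcal A(F)\,\Delta'F\,dz .
\]
By \eqref{maj} the $s$-mean of this is at most $\eta DK^{O(1)}$. None of these
exponents depends on $\eta$ or $d$. We fix $\eta$ so that the second term
contributes at most $D\le G/K$. This also fixes $D\le K^{O(1)}$.

\emph{The vortex cores.} Where $0<\chi_1<1$, the chain rule and
\eqref{box}--\eqref{maj} give $|\tau_0(U_0)|\le K^{O(1)}\mathcal W$, with an exponent
independent of $d$. This set lies in $|v|\lesssim d$, so it contributes
$K^{O(1)}d^{1/4}$. We fix $d$ so that this is at most $1$.
\end{proof}

\subsection{Proof of Theorem \ref{block}}
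Return to the original variables. For $j=1,2$, let $\zeta_j(\theta)$ equal $1$ on
$[jr,\eps-jr]$ and vanish outside $[(j-1)r,\eps-(j-1)r]$. Let $\chi_3$ equal $1$ near
\[
 \{\theta\in\{4r,\eps-4r\},\ |z|\le2r,\ t\in\supp a\},
\]
with support in $\{0<t<T,\ |z|<3r\}$, within distance $r$ of these two values of
$\theta$. It varies at scale $1/K$ in $t$ and at scale $r$ in $(\theta,z)$. Put
\[
 U=Y(t,\zeta_1\chi_0)
 +H\bigl(\sigma+D(M\zeta_2\Phi+1_{[4r,\eps-4r]}(\theta)\Psi),\,1-(1-\chi)(1-\chi_3)\bigr)
 -\gamma(\sigma).
\]
As before, this is a $C^3$ map into $N$, and (a) follows from the form of $\Phi$.

For $5r\le\theta\le\eps-5r$ the map $U$ is the rescaled $U_0$, whose period in
$\theta$ is $r^2/M$. There Lemma \ref{model} gives (b), with $\phi_0-\phi_1=(a^m)'$,
up to the terms from $\partial_t^2$ in \eqref{ray}. After subtracting $\tau(y)$,
these are $\preceq V$. In the two remaining intervals of length $5r$ we have
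$|E|\preceq r^{-2}$ for $|z|\le4r$, since \eqref{ray} contains only one
$\theta$-derivative. For $|z|\ge4r$ we have $|E|\preceq|f|+r^{-1}V+r^{-2}V^2$. All
these additional errors have norm $\preceq(r/\eps)w$, which proves (b).

Finally, $|\nabla_z\xi|\lesssim GKr^{m-2}|z|^{1-m}$ for $|z|\ge4r$. This contributes
$\lesssim\eps(GKr^{m-2})^2r_2^{2-m}\lesssim Kw$ to (c). The derivatives in $t$ and
$\theta$ contribute $\preceq r^{m-1}\le(r/\eps)w$. \qed

\section{The tension may be reduced}
Fix a state as in Proposition \ref{step}. Choose $L$ large and then $c_0\ll1/L$,
depending on $n$ and $N$. Take a Whitney cover by balls $B_i=B(X_i,\rho_i)$, with
dyadic radii $\rho_i\in(\frac12c_0\rho(X_i),c_0\rho(X_i)]$, such that the balls
$B_i^*=LB_i$ have bounded overlap. Let $\chi_i$ be a subordinate partition of unity,
smooth at scale $\rho_i$. Objects attached to $B_i$ are described in \emph{local
units}, in which $\rho_i=1$. The quantities in the definition of $\E$, and the
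energy, are multiplied by $\rho_i^{n-2}$ on returning to the original units.

For a nonnegative sequence $e=(e_i)$, put
\[
 [e]=\sup_{\varrho,t}\sum_{\rho_i=\varrho,\ |t_i-t|\le\varrho}\varrho^{n-2}e_i,
 \qquad e_i^*=\sum_{B_j^*\cap B_i^*\ne\emptyset}e_j .
\]
Bounded overlap gives $[e^*]\lesssim[e]$ and
$[\rho_i^{1-n}\int_{B_i}|f|]\lesssim\|f\|$. As there are $\lesssim\log\lambda$ radii,
\begin{equation}\label{sum}
 \supp f_i\subset B_i^*,\quad\|f_i\|\le\rho_i^{n-2}e_i
 \quad\Longrightarrow\quad\Bigl\|\sum f_i\Bigr\|\lesssim[e]\log\lambda .
\end{equation}
Call $B_i$ active if it meets $\mathcal Z$. For active balls put, in local units,
\[
 e_i=\lambda^{-3}+\int_{B_i}|\tau(u)|+|\partial\tau(u)|+|R|,
\]
and put $e_i=0$ otherwise. Then $e_i\lesssim1$ and $[e]\lesssim\E+\lambda^{-1}\lesssim\E$.

\begin{theorem}\label{tension}
There are a $C^3$ map $v$ into $N$ and a vector measure $S$ with
$\Div S=\kappa(v)$, such that $v=u$ and $S=0$ outside the active $B_i^*$, and
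\begin{gather*}
 \|\tau(v)\|\lesssim\Lambda^{-2}\E\log\lambda,\qquad
 |S|(B_i)\lesssim\Lambda^{-2}\rho_i^ne_i^{**},\\
 \rho^j|\partial^jv|\le\Lambda^{O(1)}\ \ (j\le3),\qquad
 \bigl\|\rho|\partial\tau(v)|+|\partial(v-u)|^2\bigr\|\le\Lambda^{O(1)}\E .
\end{gather*}
\end{theorem}

In the proof we put $\ell=\Lambda^{-10}$, $K=\ell^{-3}$, and $\eps=\Lambda^{-C}$ for a
large $C=C(k)$. We let $\pi_\ell$ be a mollifier on $\R^{1+n}$ at scale $\ell$.

\subsection{The tension is balanced by bars}
For active $i$, define $\delta_i$ by $\delta_i^{m-2}=\Lambda^{-2}e_i$. Then
\begin{equation}\label{delta}
 \Lambda^{-4}\le\delta_i\ll1,\qquad e_i\delta_i^{-m}\le\Lambda^{10}.
\end{equation}
Write $x=(x_1,x')$. For each $p\in\mathcal P$ we create a \emph{hub}
\[
 \{|t-t_i|\le L/2,\ |x_1-x_{i,1}|\le L/2,\ |x'-x'_{i,p}|\le2\delta_i\}
\]
on which the map equals $p$. To do so we contract $u|_{B_i^*}$ to $p$, using a cutoff
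of scale $1$ in $(t,x_1)$ and $\delta_i$ in $x'$. The centers $x'_{i,p}$, within
distance $1$ of $x_i'$, are chosen successively so that the modified regions are
disjoint. Call the new map $u_1$. On a modified region,
$|\partial^ju_1|\lesssim\delta_i^{-j}$, and the time slices have volume
$\lesssim\delta_i^m$. So the hubs of $B_i$ change $\tau$ and $J$ by
$\lesssim\Lambda^{-2}e_i$ in norm.

A \emph{bar} $b=(X,X',\gamma,l)$ consists of two null separated points and a bar
system. Its force is $\dot\gamma(0)\delta_X-\dot\gamma(l)\delta_{X'}$, and its charge
distribution is $\mu_b(\delta_X-\delta_{X'})$, where $\mu_b=\mu(\gamma,\dot\gamma)$.
Reversing $\gamma$ if necessary, we may always assume that $X'$ is later than $X$ and
that bars have nonnegative weights.

Let $\omega$ be a random point of the unit ball of $\R^{1+n}$, with smooth density.
The \emph{terminal} of the hub $(i,p)$ is
$X_{i,p}=(t_i,x_{i,1},x'_{i,p})+\delta_i\omega$. Given $X\in10B_i$ and a geodesic
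with $\gamma(l)=p$, we \emph{link} $X$ to this terminal by five bars. The first uses
$(\gamma,l)$ and ends at time $t_i+30+\omega_0$ on the $(t,x_1)$-plane through
$X_{i,p}$. The other four have $l=0$ and pass the vector $\dot\gamma(l)$ on to
$X_{i,p}$ along null segments in that plane. They can be chosen inside the hub, with
durations at least $1$. The total force of the link is
$\dot\gamma(0)\delta_X-\dot\gamma(l)\delta_{X_{i,p}}$.

We use three kinds of links. First, decompose $-\chi_i\tau(u)(X)$ by Lemma
\ref{statics}(i), link the \emph{source} $X$ to the corresponding terminals, and
integrate in $X$. This produces the force $-\chi_i\tau(u)\,dX$, together with a system
at the terminals of $B_i$ whose total charge is
\begin{equation}\label{qij}
 \int\chi_i\kappa(u)=\sum_jq_{ij},\qquad
 q_{ij}=-q_{ji}=\int(\chi_i\partial\chi_j-\chi_j\partial\chi_i)\cdot R .
\end{equation}
Note that $|q_{ij}|\lesssim\min(e_i,e_j)$. Second, for $i<j$, represent $q_{ij}$ by a
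system on $\mathcal P_0$, using a fixed linear right inverse in Lemma
\ref{statics}(ii). Move this system from the terminals of $B_i$ to those of $B_j$ by
links with $l=0$. The system left at each $B_i$ has total charge zero. Third, cancel it
by links between the terminals of $B_i$, using Lemma \ref{statics}(iii).

Average over $\omega$, and let $\nu_i$ be the resulting measure on the bars of the links
that end at a terminal of $B_i$. Its mass is $\lesssim e_i$. Denoting its total force by
$F_i$, we have
\begin{equation}\label{balance}
 \sum_iF_i=-\tau(u),\qquad
 \sum_i\int\mu_b(\delta_X-\delta_{X'})\,d\nu_i=-\kappa(u).
\end{equation}
Here $F_i$ is $-\chi_i\tau(u)$ plus boundedly many smooth bumps of mass $\lesssim e_i$
and width $\gtrsim\Lambda^{-4}$. Mollifying changes the bumps by
$\lesssim\ell\Lambda^8e_i$ in norm. For each fixed radius, it changes
$\sum\chi_i\tau(u)$ by $\lesssim\ell\E$. Hence, with $\pi_\ell$ in the local units of $B_i$,
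\begin{equation}\label{moll}
 \Bigl\|\tau(u_1)+\sum_iF_i*\pi_\ell\Bigr\|\lesssim\Lambda^{-2}\E\log\lambda .
\end{equation}

We also have, for every ball $B$ of radius $\lesssim\ell$,
\begin{equation}\label{dens}
 \nu_i\{b:[X,X']\cap B\ne\emptyset\}\preceq\ell^n .
\end{equation}
Indeed, for $0\le c\le1$ the $x'$-coordinate of $(1-c)X+cX'$ has density $\preceq1$
under $\nu_i$. For bars with a source and $c\le\frac12$ this holds because
$|\tau(u)|\lesssim1$. In all other cases it follows from the dependence on $\omega$ and
\eqref{delta}. Summing over $O(1/\ell)$ values of $c$ gives a bound
$\preceq\ell^{n-2}\preceq\ell^n$.

\subsection{The bars can be kept apart}
Discard the bars whose source lies in one of the modified regions. Their mass is
$\lesssim\Lambda^{-2}e_i^*$. Their mollified force obeys the same bound in $\|\cdot\|$:
at the sources by the slice volume of these regions, and at the other ends because the
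time $t_i+30+\omega_0$ has bounded density. Every remaining bar satisfies
$u_1(X)=\gamma(0)$ and $u_1(X')=\gamma(l)$.

Divide the remaining bars of $\nu_i$ into $\Lambda^{O(n)}$ classes, in each of which
$X,X',\dot\gamma(0),l$ vary by at most $1/K$. Bars with a source are kept in separate
classes. Choose a representative of each class $\mathcal C$, and let $w$ be its weight
from Theorem \ref{block}. Put $\eps_1=\eps/K$. For each $h\in\eps_1\Z^{1+n}$, take
\[
 \bigl\lfloor\nu_i(\mathcal C)\,\eps_1^{n+1}\pi_\ell(h)/w\bigr\rfloor
\]
copies of the representative, translated by $h$. From now on $b$ denotes such a copy,
and $\Sigma_b,V_b,f_b,w_b$ are its objects from Section 4. Each copy will be translated
once more, by at most $\eps_1$. The weight lost in rounding is at most
$\Lambda^{O(n)}\eps^{-n}r^{m-2}\le\Lambda^{O(n)}\eps^{n/200}\le\lambda^{-4}$.
Whatever the last translations are,
\begin{equation}\label{riemann}
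 \Bigl\|\sum_{b\text{ of }B_i}f_b-F_i*\pi_\ell\Bigr\|\lesssim\Lambda^{-2}e_i^* .
\end{equation}
Indeed, passing to representatives costs $\lesssim K^{-1}\ell^{-2}e_i$, and rounding
costs $\lesssim K\lambda^{-4}$. Each $\varphi_j$ is supported within $O(1/K)$ of an end of
its bar, and its Riemann sums of mesh $\eps_1$ equal $1+O(1/K)$. So replacing the sum
over $h$ by $\pi_\ell$ again costs $\lesssim K^{-1}\ell^{-2}e_i$.

For $\eps_1\le a\lesssim\eps$, the translations $h$ that make a ribbon meet a given ball
of radius $a$ lie in a set of volume $\lesssim\eps a^m$. By \eqref{dens} and
$w\ge\eps r^{m-2}$,
\begin{equation}\label{count}
 \#\{b:\Sigma_b\text{ meets a given ball of radius }a\}\preceq a^mr^{2-m}.
\end{equation}
In particular $\sum_b|f_b|\preceq1$. Define $r_1$ by $(r_1/r)^{m-2}=\eps^{-1/2}$, so that
$r_2\ll r_1\ll\eps_1$. Let $T_b$ be the $r_1$-neighborhood of $\Sigma_b$.

\begin{lemma}\label{apart}
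The last translations can be chosen so that the $T_b$ are pairwise disjoint. Then
\begin{equation}\label{pot}
 \sum_{b:\,X\notin T_b}V_b(X)\lesssim\eps^{0.48}\qquad\text{for all }X .
\end{equation}
\end{lemma}
\begin{proof}
Place the ribbons one at a time, and note that overlapping $B_i^*$ have comparable units.
Cover the next ribbon by $O(\eps/\eps_1^2)$ balls of radius $\eps_1$. By \eqref{count},
$\preceq\eps_1^mr^{2-m}$ ribbons pass near each ball. Each of them forbids only
translations within $O(r_1)$ of an affine space of dimension at most $4$. These form a
fraction $\lesssim(r_1/\eps_1)^{m-2}$ of all admissible translations. The total forbidden
fraction is $\preceq\eps(r_1/r)^{m-2}=\eps^{1/2}$, which is less than $1$.

If $X\notin T_b$, then
$V_b(X)\lesssim r^{m-2}r_1^{-m}\int_{T_b\cap B(X,C\eps)}|X-X'|^{-m}dX'$. Since the $T_b$
are disjoint subsets of $\R^{m+2}$, the sum is
$\lesssim(r/r_1)^{m-2}(\eps/r_1)^2\le\eps^{1/2}(\eps/r)^2=\eps^{0.48}$.
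\end{proof}

\subsection{Proof of Theorem \ref{tension}}
For each $b$, let $y_b(t)$ be the restriction of $u_1$ to its light ray, modified within
$3/K$ of the ends and extended so as to meet the hypotheses of Theorem \ref{block}. Near
an end lying in a hub no modification is needed. Since $|\partial u_1|\lesssim\Lambda^4$,
we have $|u_1-y_b|\lesssim o_b(t)+\Lambda^4\eps$ on $\supp V_b$. Here $o_b=\Lambda^{-6}$ at
times within $4/K$ of the source of $b$, if it has one, and $o_b=0$ otherwise.

The source times have density $\lesssim\|\chi_i\tau(u)\|\lesssim e_i$ under $\nu_i$, by the
fundamental theorem of calculus in $t$. After the discretization and the translations by
$h$, the copies with source time in a given interval of length $O(1/K)$ thus have total
weight $\lesssim e_i/K$. Consequently
\begin{equation}\label{osc}
 \sup_t\sum_{b\text{ of }B_i}o_b(t)\,Kw_b\lesssim\Lambda^{-6}e_i .
\end{equation}

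Let $U_b=y_b+\xi_b$ be given by Theorem \ref{block}. Let $\chi_b$ equal $1$ within distance
$r_2$ of $\Sigma_b$ and $0$ beyond distance $2r_2$. Define
\[
 d_b=u_1-y_b+\sum_{b'\ne b}\xi_{b'},\qquad
 v=\Pi\Bigl(u_1+\sum_b\xi_b-\sum_b\chi_bd_b\Bigr).
\]
Outside the tubes, $v=\Pi(u_1+\sum\xi_b)$. In $T_b$, $v=\Pi(U_b+(1-\chi_b)d_b)$. In both
cases the perturbation is small by \eqref{pot}, so $v$ is well defined. For an $N$-valued
$U$ and a small $\zeta$, the chain rule gives
\begin{equation}\label{chain}
\begin{split}
 |\tau(\Pi(U+\zeta))-\tau(U)-(\Box\zeta)^\top|
 \lesssim{}&|\zeta|\bigl(|\tau(U)|+|\Box\zeta|+|\partial U|^2\bigr)\\
 &+|\partial\zeta|\bigl(|\partial U|+|\partial\zeta|\bigr),
\end{split}
\end{equation}
where $\top$ denotes projection onto $T_UN$.

Call a term negligible if it is $\preceq\eps^{0.48}r^{-2}\sum_bV_b$. Such a term contributes
$\preceq\eps^{0.46}w_b$ for each $b$. Terms $\preceq1$ on the tubes are negligible, as
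$V_b\gtrsim\eps^{1/2}$ on $T_b$. Off $T_b$, the curve $y_b$ is locally constant on
$\supp\xi_b$, so $\Box\xi_b=f_b+E_b+O(|\partial\xi_b|^2)$. We apply \eqref{chain}, using
Theorem \ref{block}(a) and \eqref{pot}.

Outside the tubes, take $U=u_1$ and $\zeta=\sum\xi_b$. Up to negligible terms,
\[
 \Bigl|\tau(v)-\tau(u_1)-\sum f_b\Bigr|\lesssim\sum\bigl(|E_b|+o_b|f_b|\bigr).
\]
In $T_b$, take $U=U_b$ and $\zeta=(1-\chi_b)d_b$. There $\tau(u_1)$, $\tau(y_b)$ and
$\sum|f_{b'}|$ are negligible, and $|\Box d_b|\le\sum_{b'\ne b}|E_{b'}|$ up to negligible
terms. So, again up to negligible terms, the same left side is
\[
 \lesssim\sum_{b'}|E_{b'}|
 +o_b\bigl(r_2^{-2}1_{\supp\chi_b}+1_{|z|\ge r_2}|\partial\xi_b|^2\bigr).
\]
Each of the three functions multiplying $o_b$ has norm $\lesssim Kw_b$. Hence Theorem
\ref{block}(b), \eqref{osc}, \eqref{riemann}, \eqref{moll} and \eqref{sum} give the bound
for $\|\tau(v)\|$. Moreover, $|\partial^j(v-u_1)|\le\Lambda^{O(1)}\sum V_b$ for $j\le3$,
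while $\sum V_b\lesssim1$ and $\|V_b\|\le w_b$. Together with the bounds on the hubs, this
gives the second line of the theorem.

It remains to find $S$. Put $J_b=J(U_b)-J(y_b)$. Since $v=U_b$ where $\chi_b=1$, Theorem
\ref{block}(a) shows that $S_0=J(v)-J(u_1)-\sum J_b$ satisfies
$|S_0|\preceq r^{-1}\sum V_b$. It thus has mass $\preceq\eps^{0.99}w_b$ for each $b$. By
\eqref{noether} and \eqref{balance},
\begin{gather*}
 \kappa(v)=\Div\bigl(J(u_1)-J(u)+S_0\bigr)+\sum_i\varsigma_i,\\
 \varsigma_i=\sum_{b\text{ of }B_i}\Div J_b-\int\mu_b(\delta_X-\delta_{X'})\,d\nu_i .
\end{gather*}
By Theorem \ref{block}(a),(b), $\Div J_b=\kappa(U_b)-\kappa(y_b)$ differs from
$w_b\mu_b(\varphi_0-\varphi_1)$ by $\lesssim w_b/K$ in $L^1$. The copies reproduce $\nu_i$
up to displacements $O(\ell)$ and an error $\lesssim\Lambda^{-2}e_i^*$ in mass. So
$\varsigma_i$, which has integral zero, is $\lesssim\Lambda^{-2}e_i^*$ on $1$-Lipschitz
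functions. By the Hahn--Banach theorem it is the divergence of a measure of that mass on the
closure of $B_i^*$. Adding these measures to $J(u_1)-J(u)+S_0$ gives $S$. \qed

\section{The stress may be reduced}
The stress $S$ is small compared with the old scale $\rho$, but not compared with the much
finer scale of $v$. We now replace it by thin null pulses that carry the same charge. The
price is only a power of $\log\lambda$. Together with Theorem \ref{tension}, the next
result proves Proposition \ref{step}, since $C\log^3\lambda\le\Lambda$ for large $\lambda$.

\begin{theorem}\label{stress}
There is a state $(u',R',\rho')$ of size
$(\Lambda^{O(1)}\lambda,\,C\Lambda^{-2}\E\log^3\lambda)$ with $\rho'\le\rho/2$ and
$\||\partial(u'-v)|^2\|\le\Lambda^{O(1)}\E$, such that $u'=v$ and $R'=0$ at distance more
than $\sup\rho$ from $\mathcal Z$.
\end{theorem}

In this section $\eps$ is a new dyadic number comparable to $\Lambda^{-C}$, with $C=C(k)$
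large. In local units, $v$ has $C^3$ norm $\preceq1$. We use only the balls $B_i$ that meet
$\supp\tau(v)\cup\supp S$.

\subsection{The wires}
Define $q_{ij}$ by \eqref{qij} with $S$ in place of $R$. Let $\pi_{ij}=\pi_{ji}$ be a smooth
probability density of unit scale in $B_i\cup B_j$. The $C^1$ functions
$\kappa_i=\chi_i\kappa(v)-\sum_jq_{ij}\pi_{ij}$ have integral zero and sum to $\kappa(v)$.

Use linear coordinates adapted to the null basis $L_0=\partial_t-\partial_1$,
$L_\alpha=\partial_t+\partial_\alpha$, $1\le\alpha\le n$. Let $\mathcal M_\alpha$ integrate
out the first $\alpha$ coordinates and replace them by fixed bumps of integral one. Then
$\mathcal M_0\kappa_i=\kappa_i$ and $\mathcal M_{n+1}\kappa_i=0$. The difference
$(\mathcal M_\alpha-\mathcal M_{\alpha+1})\kappa_i$ is the $L_\alpha$-derivative of a
function with compact support. Expanding in a basis of $\g^*$, we write $\kappa_i$ as a sum
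of boundedly many terms $\mathsf q\,L_\alpha\Theta$, with $\Theta$ supported in
$\frac18B_i^*$. They satisfy $|L_\alpha\Theta|\preceq1$ and
\begin{equation}\label{theta}
 \int|L_\alpha\Theta|\,dx\lesssim\int\chi_i|\kappa(v)|\,dx+e_i',\qquad
 \int|L_\alpha^2\Theta|\,dX\lesssim e_i'+\int_{B_i}|\partial\kappa(v)|,
\end{equation}
the first at each time. Here $e_i'=\int_{B_i}|\kappa(v)|+|S|(B_i)$, and
$[e']\lesssim\Lambda^{-2}\E\log\lambda$.

To each term we attach a family of \emph{wires}. These are the lines of direction $L_\alpha$
through a translate of $\{0\}\times\eps\Z^n$ that pass within $O(\eps)$ of $\supp\Theta$.
Each family interacts with boundedly many others, and their lattices of lines have a common
period comparable to $\eps$. So the translates can be chosen successively such that, for
overlapping $B_i^*$, distinct wires are at distance at least $c\eps$, with $c\gtrsim1$.

For each family, take a partition of unity $\varphi_b$ on $\supp\Theta$, indexed by its
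wires, with $\varphi_b$ constant along $L_\alpha$ and supported within $O(\eps)$ of the
wire $b$. Put
\[
 \kappa_b=\mathsf q\,\varphi_bL_\alpha\Theta,\qquad q_b(t)=\int\varphi_b\Theta\,dx,\qquad
 \bar q_b=\sup|q_b'|+\lambda^{-3}\eps^n .
\]
Then $\sum_b\kappa_b=\kappa(v)$, $\int\kappa_b\,dx=q_b'\,\mathsf q$, and
$\bar q_b\preceq\eps^n$. Let $\tilde q_b$ be $q_b$ mollified at scale $\eps^2$, and for
$|t-t_i|\le L$ put
\[
 \Omega_b(t)=|\tilde q_b'(t)|+\int|\kappa_b(t)|\,dx+\eps^{1/4}\bar q_b .
\]
Sums over wires at a given time are taken in the original units. Since
$\sup|q_b'|\le\int\varphi_b|L_\alpha^2\Theta|$, Theorem \ref{tension} and \eqref{theta} give,
after summing over each radius separately,
\begin{equation}\label{omega}
 \sup_t\sum_b\bar q_b\preceq\E,\qquad
 \sup_t\sum_b\Omega_b(t)\lesssim\Lambda^{-2}\E\log^2\lambda .
\end{equation}

\subsection{The pulses}
Fix a wire and use its ray coordinates. Put
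\[
 r^m=\eps^{1/2}\bar q_b,\qquad h=\eps^3r^2,\qquad a(t)=-r^{-m}\tilde q_b(t).
\]
Then $\Lambda^{-4}\eps^2\le r\ll\eps$, $|a|+|a'|\lesssim\eps^{-1/2}$, and each further
derivative of $a$ costs $\eps^{-2}$. Any quantity $\preceq r^m$ is at most $\Omega_b$.

Let $y(t)$ be the restriction of $v$ to the wire. Lemma \ref{fill}, after rescaling $t$, gives
a homotopy $Y(t,c)$ from $y$ to $p_0$. Its derivatives in $c$ alone are $\lesssim1$, and its
other derivatives are $\preceq1$. Let $\chi$ be a smooth cutoff in $(t,\theta/r^2,z/r)$, equal
to $1$ on $\{|t-t_i|\le L/4,\ |\theta|\le r^2,\ |z|\le2r\}$ and supported in the \emph{box}
$\{|t-t_i|\le L/2,\ |\theta|\le2r^2,\ |z|\le3r\}$. In the box, replace $v$ by
\[
 \Pi\bigl(Y(t,\chi)+(1-\chi)(v-y)\bigr).
\]
This map equals $p_0$ where $\chi=1$. There we insert $W_{a(t)}(\theta/h,z/r)$ from Lemma
\ref{stack}. Before and after $\supp a$, we contract $W_0$ in unit time through profiles of
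charge zero. Doing this for all wires defines $u'$. The pulses occupy the set
\[
 P_b=\{|t-t_i|\le L/2,\ -h\le\theta\le(|a(t)|+1)h,\ |z|\le3r\}.
\]
In the original units, and with a small $c_1\gtrsim1$, define
\[
 \rho'=c_1\min\Bigl(\eps\rho,\ \inf_b\bigl(h_b+\dist(\cdot,P_b)\bigr)\Bigr).
\]
This function is $1$-Lipschitz and at least $\Lambda^{-O(1)}\lambda^{-1}$. For $j\le3$ we have
$|\partial^ju'|\lesssim h^{-j}$ on $P_b$, $|\partial^ju'|\lesssim r^{-2j}$ on the rest of the
box, and $|\partial^ju'|\preceq1$ elsewhere. So $|\partial^ju'|\le(\rho')^{-j}$.

By \eqref{ray}, the quantity $|\tau(u')|+\rho'|\partial\tau(u')|$ is $\preceq r^{-2}$ in the
box, except on two $\theta$-intervals of length $\lesssim h$, one at each end of $P_b$. On
these it is $\lesssim(1+|a'|)/h$. Its integral over a time slice of the box is therefore
$\lesssim\Omega_b(t)$. Outside the boxes, $u'=v$ and $\rho'\le\eps\rho$. Hence
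\begin{equation}\label{newtau}
 \bigl\||\tau(u')|+\rho'|\partial\tau(u')|\bigr\|\lesssim\Lambda^{-2}\E\log^2\lambda .
\end{equation}
The energy in a box is $\lesssim r^{m+2}h^{-2}\le\Lambda^{O(1)}\bar q_b$. By \eqref{omega},
this gives the energy bound in Theorem \ref{stress}.

Let $g_b$ be the restriction of $\kappa(u')-\kappa(v)$ to the box. We claim that
\begin{equation}\label{left}
 \int(\kappa_b+g_b)\,dx=\mathsf e_b'(t),\qquad|\mathsf e_b|\lesssim\eps^2\bar q_b,
\end{equation}
with $\mathsf e_b$ supported in $|t-t_i|\le L/2$. By \eqref{noether} we may take
$\mathsf e_b=q_b\mathsf q+\int_{\rm box}(J^0(u')-J^0(v))\,dx$. The $\theta$-derivative of the
pulses contributes exactly $r^ma\,\mathsf q=-\tilde q_b\mathsf q$, and
$|q_b-\tilde q_b|\lesssim\eps^2\bar q_b$. The cutoff contributes an expression
$\mathsf G(X,\chi)\partial_\theta\chi$, where $\mathsf G$ has Lipschitz constant $\preceq1$.
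If we freeze $\theta=0$ in the first argument, the integral in $\theta$ vanishes, and the
error is $\preceq r^{m+2}$. All remaining terms are also $\preceq r^{m+2}$, and
$r^{m+2}\le\eps^{5/2}\bar q_b$. This proves \eqref{left}.

\subsection{Proof of Theorem \ref{stress}}
It remains to write $\kappa(u')=\sum_b(\kappa_b+g_b)$ as $\Div R'$ with the right bounds. The
point is to move the charge away from the pulses without crossing them. We work on a time slice
and use Bogovskii's operator \cite{Bo}. For a probability density $\pi$, let $\mathcal B_\pi g$
be the superposition of the oriented segments from $x$ to $\tilde x$, with weight
$g(x)\pi(\tilde x)\,dx\,d\tilde x$. Then
\[
 \Div_x\mathcal B_\pi g=g-\Bigl(\int g\Bigr)\pi,\qquad
 |\mathcal B_\pi g|\lesssim|g|*|x|^{1-n}.
\]
The bound holds when $\pi\lesssim\eps^{-n}$ and both supports lie in a ball of radius $O(\eps)$.

Let $\pi^\pm$ be bumps of radius $c\eps/10$ centered at $\theta=\pm c\eps/4$, $z=0$. Let $g^\pm$
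be the restriction of $g_b$ to $\pm\theta>0$, and put
$\tilde g=\kappa_b+\sum_\pm(\int g^\pm)\pi^\pm$. By \eqref{left}, the field
\[
 R_b=\mathcal B_{\pi^+}g^++\mathcal B_{\pi^-}g^-+\mathcal B_{\pi^+}\tilde g
 +\mathsf e_b\,\pi^+L_\alpha
\]
has divergence $\kappa_b+g_b$. It is supported within $O(\eps)$ of the wire, so these supports
have bounded overlap. We put $R'=\sum R_b$ and estimate the terms in turn.

Consider a segment used by $\mathcal B_{\pi^+}g^+$, starting at $\theta=\theta_0>0$. It stays at
distance $\gtrsim\eps$ from the other wires, and $\theta$ grows along it at rate $\gtrsim1$.
So the integral of $1/\rho'$ along it is $\lesssim\log\lambda+(|a|+1-\theta_0/h)_+$. The second
term is large only for $0<\theta_0<(|a|-1)h$. That part of $g^+$ has mass
$\preceq r^{m-2}h|a|$, and $r^{m-2}h|a|^2\lesssim\eps^2r^m$. For $g^-$ there is no second term.
Therefore
\[
 \int|\mathcal B_{\pi^\pm}g^\pm|/\rho'\,dx\lesssim\Omega_b(t)\log\lambda .
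\]
Integrating the kernel $|x|^{-m}$ first in $z$, and using the bounds on $\tau(u')$ above, we
also get $|\mathcal B_{\pi^\pm}g^\pm|\lesssim\eps^{-1/2}\log\lambda$.

Next, $\int|\tilde g|\,dx\lesssim\Omega_b(t)$ and $|\tilde g|\preceq1$, so that
$|\mathcal B_{\pi^+}\tilde g|\preceq\eps$. Boundedly many wires $b'$ come near $b$. Outside the
balls of radius $10r_{b'}$ around them,
$1/\rho'\lesssim\eps^{-1}+\sum_{b'}(r_{b'}+\dist(\cdot,b'))^{-1}$. The convolution of this
weight with $|x|^{1-n}$ over a ball of radius $O(\eps)$ is $\lesssim\log\lambda$. On the ball
around $b'$ we have $\int dx/\rho'\lesssim r_{b'}^m(|a_{b'}|+\log\lambda)\lesssim\bar q_{b'}$.
Hence
\[
 \int|\mathcal B_{\pi^+}\tilde g|/\rho'\,dx
 \lesssim\Omega_b(t)\log\lambda+\sum_{b'}\eps^{1/2}\bar q_{b'} .
\]
Finally, $|\mathsf e_b|\pi^+\preceq\eps^2$ and
$\int|\mathsf e_b|\pi^+/\rho'\,dx\lesssim\eps\bar q_b$.

Altogether $|R'|\lesssim\eps^{-1/2}\log\lambda$, which gives $|R'|\le1/\rho'$. By
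\eqref{omega}, $\|R'/\rho'\|\lesssim\Lambda^{-2}\E\log^3\lambda$. All changes in Sections 5 and
6 take place within $O(c_0L)\sup\rho\le\sup\rho$ of $\mathcal Z$. Together with \eqref{newtau},
this proves Theorem \ref{stress}, and with it Proposition \ref{step}. \qed

\end{document}
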